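# The section conjecture for non-isotrivial curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Grothendieck's section conjecture for every hyperbolic curve over a finitely generated field of characteristic zero that cannot be defined over $\overline{\mathbb Q}$. It follows that the birational section conjecture holds over every such field of positive transcendence degree, and that the section conjecture for projective curves reduces to number fields. We also deduce that, over finitely generated fields, every open homomorphism from the fundamental group of a smooth variety to that of an elementary anabelian variety comes from a morphism.

## 1. Introduction

"Finitely generated" means finitely generated over $\mathbb Q$. Curves and varieties are smooth and geometrically connected. A hyperbolic curve $U$ over a field $K$, with compactification $C$, has an exact sequence
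$$1\to\Delta\to\pi_1(U)\to G_K\to1 .$$
A section of this sequence is *geometric* if it comes from a point of $U(K)$. It is *cuspidal* if its image lies in a decomposition group of a $K$-point of $C\setminus U$. Grothendieck's section conjecture [G1] asserts that, for $K$ finitely generated, every section is geometric or cuspidal. It is classical that distinct points then give non-conjugate sections [St]; we call this fact *injectivity*.

Call $U$ *isotrivial* if $U_{\overline K}$ is the base change of a curve over $\overline{\mathbb Q}$.

**Theorem A.** *The section conjecture holds for every non-isotrivial hyperbolic curve $U$ over a finitely generated field $K$. In particular, if $U$ is projective, then $U(K)$ is in bijection with the $\Delta$-conjugacy classes of sections. For projective $U$ this remains true when $\Delta$ is replaced by its maximal pro-$p$ quotient, for any prime $p$.*

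For example, the conjecture holds for $y^2=x(x-1)(x-2)(x-3)(x-t)$ and for $\mathbb P^1\setminus\{0,1,\infty,t\}$ over every finitely generated extension of $\mathbb Q(t)$.

**Corollary B (birational section conjecture).** *Let $K$ be finitely generated of positive transcendence degree, and let $C$ be any projective curve over $K$. Every section of $G_{K(C)}\to G_K$ has image in a decomposition group of a point of $C(K)$.*

**Corollary C.** *If the section conjecture holds for projective hyperbolic curves over number fields, then it holds for projective hyperbolic curves over all finitely generated fields.*

An *elementary anabelian variety*, or *hyperbolic polycurve*, over $k$ is a variety $Y$ with a tower $Y=Y_n\to\dots\to Y_0=\operatorname{Spec}k$ of families of hyperbolic curves.

**Theorem D.** *Let $k$ be finitely generated, $X$ a variety over $k$, and $Y$ a hyperbolic polycurve over $k$. Every open homomorphism $\pi_1(X)\to\pi_1(Y)$ over $G_k$ is induced, up to $\pi_1(Y_{\bar k})$-conjugacy, by a unique $k$-morphism $X\to Y$.*

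This is Grothendieck's Hom-conjecture for elementary anabelian varieties, with the necessary correction that the morphism need not be dominant (see [Ca]).

### Previous results

*The section conjecture.* Until 2026, the projective curves known to satisfy the conjecture were curves with no sections at all; see [HS, St, Ha, LLSS]. A proof of the analogue over finite extensions of $\mathbb Q_p$ was announced in September 2026 [OA]. We do not use it. Luo and Watanabe [LW] then proved the conjecture, and its pro-$p$ form, for the generic pointed curves of genus at least 3 and some closely related families. The pro-$p$ form is false over number fields [H1].

Corollary C was known assuming finiteness of certain Tate–Shafarevich groups (Saïdi [Sa]) or the weak Bombieri–Lang conjecture (Bresciani [B1]).

*The birational conjecture.* Koenigsmann proved it over $p$-adic fields [Ko]. Saïdi and Tyler reduced the finitely generated case to number fields [ST]. Bresciani [B2] and Pop [Po] treated sections that remain birationally liftable after adjoining a variable to the base field. To our knowledge, it was not known over any finitely generated field.

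*Polycurves.* Theorem D for $\dim Y=1$ is Mochizuki's theorem [Mo], which we use. Hoshi [H2] proved cases in dimension at most 4, under hypotheses on the kernel. Nagamachi [Na] treated $\dim Y=2$ assuming the section conjecture. Carlson [Ca] treated isomorphisms in all dimensions, and "stably cohomologically injective" homomorphisms for proper $K(\pi,1)$ varieties. These authors allow sub-$p$-adic base fields. Theorem D is restricted to Grothendieck's setting of finitely generated fields, but assumes only that the homomorphism is open.

We do not prove the section conjecture over number fields.

### Method

A section defines a tower of étale covers $C_n\to C$, and we must find compatible rational points on it. Following Mochizuki [Mo], we first find points $x_n\in C_n(\Lambda)$ over a $p$-adically valued field $\Lambda$ with imperfect residue field, by producing line bundles of degree prime to $p$. Here these line bundles come from the Brauer group of an arithmetic threefold.

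The main new step is to control the $x_n$ by the differential operators from Manin's proof of the geometric Mordell conjecture [Ma]. These operators are additive and $p$-adically bounded. We show that their values at $x_n$ converge to *rational functions*. Non-isotriviality then forces a limit of the $x_n$ to be algebraic. A height estimate in covers shows that the limit is unique, and hence rational.

## 2. Manin maps

In this section $E$ is a field isomorphic to $\mathbb C$, and $L$ is the function field of a curve over $E$. Fix $t\in L\setminus E$ and put $\delta=d/dt$. A *differential extension* of $L$ is a field $M\supset L$ with a derivation extending $\delta$. An algebraic extension of $L$ is one in a unique way.

Let $C/L$ be a projective curve of genus $g\ge2$, with canonical sheaf $\omega$. Call $C$ *non-constant* if $C_{\overline L}$ does not descend to $E$. Put $H=H^1_{\rm dR}(C/L)$ and $F^1=H^0(C,\omega)$. The subspace $F^1$ is Lagrangian for the cup product $\langle\ ,\ \rangle$. We write $\nabla$ both for the Gauss–Manin connection and for its contraction with $\delta$.

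### 2.1. Definition and local form

For an $L$-algebra $A$, consider the complex in degrees 1 and 2
$$\mathcal K_A=\big[\Omega^1_{C_A/E}\to\Omega^2_{C_A/E}/(\mathcal O\otimes\Omega^2_{A/E})\big].$$
It surjects onto $\omega[-1]$ with kernel $\Omega^1_{A/E}\otimes_A\Omega^\bullet_{C_A/A}[-1]$. The Katz–Oda description of $\nabla$ gives an exact sequence
$$F^1\otimes_LA\xrightarrow{\ \nabla\ }H\otimes_L\Omega^1_{A/E}\to\mathbb H^2(C_A,\mathcal K_A)\xrightarrow{\deg}A.\tag{1}$$
The map $d\log:\mathbb G_m[-1]\to\mathcal K_A$ defines a Chern class $c_{\rm dR}$. For a line bundle $\mathcal L$ of degree zero, $c_{\rm dR}(\mathcal L)$ is represented by some $\nu(\mathcal L)\in H\otimes\Omega^1_{A/E}$. Modulo the image of $\nabla$, this element is additive in $\mathcal L$ and functorial in $A$. For a differential extension $M$, contraction with $\delta$ gives
$$h(\mathcal L)\in H_M/\nabla F^1_M .$$

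For a finite sequence $P=(\eta_0,\dots,\eta_r)$ in $F^1$ and $h\in H_M$, put
$$[P]=\sum_j\nabla^j\eta_j,\qquad \mu_P(h)=\sum_{0\le i<j\le r}\delta^i\langle\nabla^{j-1-i}\eta_j,h\rangle .$$
Call $P$ a *relation* if $[P]=0$. The second sum telescopes to give
$$\mu_P(\nabla u)=\sum_j\delta^j\langle\eta_j,u\rangle-\langle[P],u\rangle ,$$
which vanishes if $P$ is a relation and $u\in F^1_M$. So each relation defines a homomorphism, the *Manin map*
$$\mu_P:\operatorname{Pic}^0(C_M)\to M,\qquad\mathcal L\mapsto\mu_P(h(\mathcal L)),$$
functorial in $M$. For $x\in C(M)$ we put $\mu_P(x)=\mu_P\big(\mathcal O((2g-2)x)\otimes\omega^{-1}\big)$.

By the Leibniz rule, $W_r=F^1+\nabla F^1+\dots+\nabla^rF^1$ is an $L$-subspace of $H$. These subspaces stabilize to a $\nabla$-stable subspace $W$. Hence every $\eta\in F^1$ is the last entry of a relation with $r\geq 1$.

Let $V\subset C$ be an affine open, and let $z\in\mathcal O(V)$ be such that $dz$ generates $\omega|_V$. For $f\in\mathcal O(V)$ write $df=f_z\,dz+f_t\,dt$ in $\Omega^1_{V/E}$. For $x\in V(M)$ put $z_j=\delta^j(z(x))$. Then
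$$\delta(f(x))=f_z(x)z_1+f_t(x).\tag{2}$$

Apply $\nu$ to $\mathcal O((2g-2)x)\otimes\omega^{-1}$ for the tautological point $x$ over $A=\mathcal O(V)$. The result is $\alpha\,dz+\beta\,dt$ with $\alpha,\beta\in H\otimes\mathcal O(V)$. The component of the class of the diagonal in $H^0(\omega)\otimes H^1(\mathcal O)$ is the Serre duality tensor. Therefore $\langle\eta,\alpha\rangle=\epsilon\,\eta/dz$ for $\eta\in F^1$, where $\epsilon=\pm(2g-2)$.

For $x\in V(M)$, functoriality gives $\mu_P(x)=\mu_P(\alpha(x)z_1+\beta(x))$. If $\eta_r=w\,dz$, then (2) yields
$$\mu_P(x)=\epsilon\,w(x)\,z_r+Q(x;z_1,\dots,z_{r-1}).\tag{3}$$
Here $Q$ is a polynomial over $\mathcal O(V)$, independent of $M$ and $x$, and it has weight at most $r$ when $z_j$ has weight $j$. For $r=2$, the coefficient of $z_1^2$ is $\epsilon w_z$.

### 2.2. Algebraicity

The following is a form of the finiteness theorems of Manin and Buium [Ma, Bu].

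**Proposition 2.1.** *Let $C$ be non-constant, $M$ a differential extension of $L$, and $x\in C(M)$. If $\mu_P(x)\in L$ for every relation $P$, then $x$ is algebraic over $L$.*

*Proof.* Suppose not. Then $x$ embeds $L(C)$ in $M$.

We first show that $z_1$ is algebraic over $L(C)$. If some nonzero $\eta\in F^1$ has $\nabla\eta\in F^1$, apply (3) to the relation $(-\nabla\eta,\eta)$. This gives $z_1\in L(C)$.

Otherwise the linear map $\nabla:F^1\to H/F^1$ is bijective, so $W_1=H$. Every form is then the last entry of a relation with $r=2$. Take two independent forms $w\,dz$ and $\tilde w\,dz$, and eliminate $z_2$ from their equations (3). We get a quadratic equation for $z_1$ over $L(C)$, with leading coefficient $\epsilon(\tilde ww_z-w\tilde w_z)\ne0$.

Thus $M_0=L(C)(z_1)$ is finite over $L(C)$. By (2), it is independent of $z$ and contains $\delta L(C)$. Hence it is stable under $\delta$.

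Let $v$ be a place of $M_0/L$, lying over a closed point $q\in C$. Take $z$ to be a uniformizer at $q$, and put $e=v(z)>0$. We claim that $v(z_1)\ge0$.

Choose a uniformizer $\varpi\in M_0$ and write the completion as $\kappa((\varpi))$, with $\kappa/L$ finite. Let $\delta_0$ act by $\delta$ on coefficients. Then
$$\delta=\delta_0+\delta(\varpi)\,\frac{d}{d\varpi}$$
on $M_0$, because both sides agree on $L(\varpi)$. Put $\rho=1-v(\delta\varpi)$ and suppose that $v(z_1)<0$. Then $\rho>0$, so $v(\delta f)=v(f)-\rho$ whenever $v(f)\ne0$. By induction,
$$v(z_j)=e-j\rho<0\qquad(j\ge1).$$

Choose a relation whose last entry $w\,dz$ does not vanish at $q$. The first term of (3) has valuation $e-r\rho<0$. A monomial $z_{j_1}\cdots z_{j_a}$ of $Q$ has all $j_i<r$ and $\sum j_i\le r$. So its valuation $ae-\rho\sum j_i$ exceeds $e-r\rho$. Hence $v(\mu_P(x))<0$, contradicting $\mu_P(x)\in L$. This proves the claim.

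By (2), $\delta$ now maps each $\mathcal O_{C,q}$ into its integral closure in $M_0$. So
$$[M_0:L(C)]^{-1}\operatorname{Tr}_{M_0/L(C)}\circ\,\delta$$
is a derivation of $\mathcal O_C$ extending $\delta$ on $L$. The Kodaira–Spencer class of $C$ therefore vanishes, contradicting non-constancy. ∎

### 2.3. The kernel

Let $D$ be a divisor on a projective curve over $\overline L$. Spread both out to a smooth projective family $f:X^\circ\to B^\circ$, where $B^\circ$ is an affine curve over $E$ with function field finite over $L$. Call $D$ *null* if its class in $H^2(X^\circ,\mathbb C)$ vanishes for some such model. Vanishing persists when $B^\circ$ is shrunk or replaced by a cover. In particular, push-forward along a finite map of curves preserves null divisors.

The next statement is the Manin–Chai theorem of the kernel [Ma, Ch]. We give a proof in our notation.

**Proposition 2.2.** *Let $D$ be a divisor of degree zero on $C_{\overline L}$. If $\mu_P(\mathcal O(D))=0$ for all relations $P$, then $D$ is null.*

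*Proof.* Let $D$ be defined over a finite extension $L'$, and let $h\in H_{L'}$ represent $h(\mathcal O(D))$. By hypothesis, $\lambda([P])=\mu_P(h)$ is a well-defined additive map $W\to L'$. It vanishes on $F^1$. Shifting the sequence $P$ by one place shows that
$$\lambda(\nabla a)=\delta\lambda(a)+\langle a,h\rangle\qquad(a\in W).$$
This identity and the Leibniz rule show, by induction on $r$, that $\lambda$ is $L$-linear on $W_r$. So $\lambda=\langle\,\cdot\,,u\rangle$ for some $u\in H_{L'}$. Since $F^1$ is Lagrangian, $u\in F^1_{L'}$. The identity now says that $h+\nabla u\in W^\perp_{L'}$.

The subspace $W^\perp$ is $\nabla$-stable and lies in $F^1$. On a suitable model it defines a local subsystem $\mathbb L\subset R^1f_*\mathbb C$ of type $(1,0)$, so $\mathbb L\cap\overline{\mathbb L}=0$.

The class of $D$ lies in $H^1(B^\circ,R^1f_*\mathbb C)\subset H^2(X^\circ,\mathbb C)$. Up to a constant factor it is represented by $(h+\nabla u)\,dt$, so it comes from $H^1(B^\circ,\mathbb L)$. Being rational, it also comes from $H^1(B^\circ,\overline{\mathbb L})$. By Deligne's semisimplicity theorem [De, 4.2.6], $\mathbb L\oplus\overline{\mathbb L}$ is a direct summand of $R^1f_*\mathbb C$. Hence the class is zero. ∎

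### 2.4. Separating points of the universal cover

**Proposition 2.3.** *Let $C$ be non-constant, and let $\widetilde C\to C_{\overline L}$ be the universal profinite or pro-$p$ étale cover. If $\tilde x\ne\tilde y$ in $\widetilde C(\overline L)$, then on some finite intermediate cover the difference of their images is not null.*

*Proof.* Enlarge $L$ so that $C$ has stable reduction and the images $x,y\in C$ of $\tilde x,\tilde y$ are rational. By Arakelov [Ar], the relative dualizing sheaf of a non-constant stable family has positive degree on every section. So $h_0=(\omega\cdot x)>0$ and $(\omega\cdot y)>0$. Let $b$ be the number of singular fibres.

We use the standard description of covers in residue characteristic zero. A stable fibre is obtained from a topological surface by contracting its vanishing cycles. After base change, a finite étale cover of $C$ extends to the stable models. Its dualizing sheaf is the pullback of $\omega$, and its vanishing cycles are the components of the preimages of those of $C$.

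Give each edge of a dual graph the thickness of its node as length, with valuations normalized on $L$. If a vanishing cycle covers another with degree $e$, then its edge is shorter by the factor $e$.

*Step 1: an inequality.* Suppose that the images $x^*,y^*$ on a cover $C^*$ are distinct and that $D=x^*-y^*$ is null. Work on the minimal regular semistable model over a large finite extension $L^*/L$. Choose a vertical $\mathbb Q$-divisor $\Phi$ such that $D+\Phi$ is orthogonal to all vertical divisors. Since $D$ is null, it is cohomologous to a vertical $\mathbb Q$-divisor. Thus
$$0=(D+\Phi)^2=D^2-\Phi^2 .$$
By adjunction, $-D^2\ge[L^*:L]\,h_0$.

The intersection matrix of a fibre is minus the Laplacian of its dual graph. Hence, as in [Zh],
$$-\Phi^2=\sum_v e_v\,r_v(x^*,y^*).$$
Here $v$ runs over the places of $L^*$, $e_v$ is the ramification index over $L$, and $r_v$ is effective resistance in the metrized dual graph of $C^*$ at $v$. It follows that
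$$h_0\le b\cdot\max_v r_v(x^*,y^*).\tag{4}$$
It remains to find covers that separate $\tilde x$ from $\tilde y$ and in which all resistances are arbitrarily small.

*Step 2: short edges.* Fix $d\ge3$. Surface groups are torsion-free and residually $p$-finite. So $\operatorname{Gal}(\widetilde C/C_{\overline L})$ has a characteristic open subgroup modulo which every vanishing cycle of every singular fibre has order at least $d$. Since the subgroup is characteristic, this condition does not depend on how nearby fibres are identified with $C_{\overline L}$. Shrink the subgroup so that the corresponding cover $C'$ separates $\tilde x$ from $\tilde y$.

All edges for $C'$ have length at most $\ell/d$, where $\ell$ bounds the edge lengths for $C$. Moreover, every component of a stable fibre of $C'$ has positive geometric genus. Indeed, a component above a rational one is a Galois cover with at least three branch points of order at least 3, and Riemann–Hurwitz applies.

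*Step 3: small resistances.* Let $N$ be a power of a prime (of $p$, in the pro-$p$ case). Let $C''\to C'$ be the cover with group $G=H_1(C',\mathbb Z/N)$. Let $\Gamma''\to\Gamma'$ be the dual graphs of the stable fibres at some place. Implied constants below depend only on $C'$.

A vertex stabilizer in $G$ is the image of the homology of a subsurface of positive genus, so it has order at least $N^2$. Hence $\Gamma''$ has $O(|G|/N^2)$ vertices. Foster's identity [Fo] says that
$$\sum_{\text{edges }a\text{ of }\Gamma''}\frac{r(a)}{\operatorname{length}(a)}=\#\{\text{vertices of }\Gamma''\}-1,$$
where $r(a)$ is the effective resistance between the ends of $a$.

Above an edge of $\Gamma'$ of length $l$ lie $|G|/e$ edges of length $l/e$, for some $e$. They are permuted transitively by $G$, so together they contribute $|G|\,r(a)/l$ to the sum. Thus $r(a)=O(N^{-2})$ for every edge $a$.

Fix generating loops $\gamma_1,\dots,\gamma_{2g'}$ on the surface underlying $C'$. Every element of $G$ is represented by a product $\prod\gamma_i^{n_i}$ with $0\le n_i<N$. Such a loop crosses vanishing cycles $O(N)$ times. So any two vertices of $\Gamma''$ are joined by a path of $O(N)$ edges. The constant is uniform in the place, since stable curves of genus $g'$ have finitely many topological types.

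Effective resistance satisfies the triangle inequality and is at most the distance. So the resistance between any two points of $\Gamma''$ is at most $2\ell/d+O(1/N)$. Taking first $d$ and then $N$ large makes (4) impossible for $C^*=C''$. ∎

## 3. Approximating Galois-invariant classes by line bundles

From now on $E=\overline{\mathbb Q}_p$. Let $\Lambda_0\subset\overline L$ be the fraction field of a strict henselization of the Gauss valuation ring of $E(t)$, and put
$$\Lambda=\Lambda_0L .$$
This is a strictly henselian valued field, finite over $\Lambda_0$. Its absolute value extends that of $E$.

**Lemma 3.1.**

1. *$G_\Lambda$ is a pro-$p$ group.*
2. *There is a constant $c_0$ with $|\delta a|\le c_0|a|$ for all $a\in\Lambda$.*
3. *If $C(\Lambda)\ne\emptyset$, each Manin map $\mu_P$ is bounded on $\operatorname{Pic}^0(C_\Lambda)$.*

*Proof.* (1) The residue field is separably closed of characteristic $p$, and the value group is divisible. So $G_\Lambda$ equals its wild inertia subgroup.

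(2) The derivation $\delta$ preserves the Gauss valuation ring, and hence its strict henselization, which is ind-étale over it. Scaling by $E^\times$ gives $|\delta a|\le|a|$ on $\Lambda_0$. For $a\in\Lambda$, write $a=\sum\operatorname{Tr}(ae_i^*)e_i$ using dual bases of $\Lambda/\Lambda_0$, and use $|\operatorname{Tr}(a')|\le|a'|$.

(3) The Jacobian $J_\Lambda\subset\mathbb P^n$ carries a Poincaré bundle. Over each standard affine chart, its class $\nu$ is a finite sum $\sum h_j\otimes f_j\,dg_j$, with $f_j,g_j$ regular. Every $y\in J(\Lambda)$ lies in a chart in which its coordinates have absolute value at most 1. Then $h(y)$ is represented by $\sum f_j(y)\,\delta(g_j(y))\,h_j$. By part (2), this element and its image under $\mu_P$ are bounded independently of $y$. ∎

Let $k\subset E$ be finite over $\mathbb Q_p$. We use the following published results.

- **(R)** An integral scheme of dimension 3, projective over $\mathcal O_k$, has a proper resolution that is an isomorphism over its regular locus [CP].
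- **(SS)** Let $\mathcal X$ be a regular proper flat $\mathcal O_k$-model of a surface $X$. An element of $\operatorname{Br}(X)$ that vanishes at every closed point of $X$ lies in $\operatorname{Br}(\mathcal X)$ [SS, Theorem 1.1.3(1)]. The purity hypothesis of that theorem holds in dimension 3, by Gabber.
- **(AG)** A regular two-dimensional scheme, proper and flat over an excellent strictly henselian discrete valuation ring, has trivial Brauer group [G2, §3].
- **(BK)** For an abelian variety $A/k$, an extension of $\mathbb Q_p$ by $V_pA$ is de Rham if and only if its class lies in the $\mathbb Q_p$-span of the Kummer classes of $A(k)$ [BK, 3.11].
- **(dR)** The $p$-adic étale cohomology of a smooth $k$-variety is de Rham [Ki]. By duality, the same holds with compact supports.

The next lemma is essentially contained in Qin's $p$-adic invariant cycle theorem [Qi]. We include a proof.

**Lemma 3.2.** *Let $X/k$ be a projective surface with a rational point $o$. Every $c\in H^2(X_E,\mathbb Q_p(1))^{G_k}$ lifts to a class $\tilde c\in H^2(X,\mathbb Q_p(1))$ that vanishes at all closed points.*

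*Proof.* Coefficients are $\mathbb Q_p(1)$ unless indicated. Let $\theta$ be the Chern class of a very ample bundle $\mathcal O(1)$. Chern classes vanish at closed points. So after subtracting a multiple of $\theta$ we may assume that $c\cup\theta=0$.

The field $k$ has cohomological dimension 2. Also $H^2(k,H^1(X_E))=0$, by Tate duality and the finiteness of rational torsion on abelian varieties over $k$. So the Hochschild–Serre spectral sequence gives a lift $\tilde c$ of $c$.

The product $\tilde c\cup\theta$ is geometrically trivial, so it has a class in $H^1(k,H^3(X_E,\mathbb Q_p(2)))$. By hard Lefschetz, we can make this class zero by changing $\tilde c$ by a lift of an element of $H^1(k,H^1(X_E))$. Subtracting a class from $H^2(k)$, we also arrange that $\tilde c|_o=0$.

By Bertini, any given closed point lies on a smooth curve $Y\in|\mathcal O(d)|$ through $o$, for large $d$. The restriction $\tilde c|_Y$ is geometrically trivial, so it has a class $\kappa\in H^1(k,H^1(Y_E))$. By hard Lefschetz, projection and the Gysin map give an isomorphism
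$$H^1(Y_E)\cong\big(H^1(Y_E)/H^1(X_E)\big)\oplus H^3(X_E,\mathbb Q_p(2)).$$
The second component of $\kappa$ is the class of $d\,\tilde c\cup\theta$, which is zero. Up to sign, the first is the class of the pullback along $c$ of
$$0\to H^1(Y_E)/H^1(X_E)\to H^2_c((X\setminus Y)_E)\to\ker\big(H^2(X_E)\to H^2(Y_E)\big)\to0;$$
see [Ja, §9] for this compatibility. That extension is de Rham by (dR).

By (BK), $\kappa$ is therefore the class of a $\mathbb Q_p$-combination of Chern classes of degree-zero line bundles on $Y$. The difference between $\tilde c|_Y$ and this combination comes from $H^2(k)$ and vanishes at $o$, so it is zero. Hence $\tilde c$ vanishes at every closed point of $Y$. ∎

**Proposition 3.3.** *Let $X\to B$ be a morphism from a projective surface to a projective curve over $k$. Suppose that $L=E(B)$ and $X\times_B\operatorname{Spec}L=C$. Let $c\in H^2(X_E,\mathbb Z_p(1))^{G_k}$ have degree zero on $C$. Then there are an integer $N\ge1$ and bundles $\mathcal L_n\in\operatorname{Pic}^0(C_\Lambda)$ such that:*

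1. *$c_1(\mathcal L_n)=Nc$ in $H^2(C_\Lambda,\mu_{p^n})$;*
2. *for every relation $P$, the sequence $\mu_P(\mathcal L_n)$ converges in $\Lambda$ to an element of $L$.*

*Proof.* Enlarge $k$ so that $X(k)\neq\emptyset$ and $t\in k(B)$. Let $\mathcal B$ be the normalization in $k(B)$ of the $t$-line $\mathbb P^1_{\mathcal O_k}$. By (R), $X$ has a regular proper flat model $\mathcal X$ mapping to $\mathcal B$.

The ring $R=\mathcal O_\Lambda\cap k(B)$ is the local ring of $\mathcal B$ at a generic point of its special fibre. Its strict henselization $R'$ embeds in $\mathcal O_\Lambda$ over $R$.

*The line bundles.* By Lemma 3.2, some multiple $Nc$ lifts to a class in $H^2(X,\mathbb Z_p(1))$ that vanishes at all closed points. Here we use that $H^2(k',\mathbb Z_p(1))=\mathbb Z_p$ is torsion-free for $k'/k$ finite. By (SS), the image of this class in $\operatorname{Br}(X)[p^n]$ lies in $\operatorname{Br}(\mathcal X)$.

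On the étale site of $\mathcal X$ put $\mathbb Z/p^n(1)=\mathbb G_m[-1]\otimes^{\mathbf L}\mathbb Z/p^n$. This restricts to $\mu_{p^n}$ on $X$, and there is an exact sequence
$$0\to\operatorname{Pic}(\mathcal X)/p^n\to H^2(\mathcal X,\mathbb Z/p^n(1))\to\operatorname{Br}(\mathcal X)[p^n]\to0 .$$
The map $\operatorname{Pic}\mathcal X\to\operatorname{Pic}X$ is surjective with finitely generated kernel, and $\operatorname{Br}\mathcal X\to\operatorname{Br}X$ is injective. So our class modulo $p^n$ has a finite nonempty set of lifts to $H^2(\mathcal X,\mathbb Z/p^n(1))$. We can therefore choose lifts $\gamma_n$ that are compatible as $n$ varies.

By (AG), $\gamma_n$ becomes the class of a line bundle $\mathcal L_n$ on $\mathcal X_{R'}$. Its degree on $C_\Lambda$ has the form $p^nd_n$. Let $\mathcal W$ be a line bundle on $\mathcal X$ extending $\omega$. Multiply $N$ and $\gamma_n$ by $2g-2$, and replace $\mathcal L_n$ by $\mathcal L_n^{2g-2}\otimes\mathcal W^{-p^nd_n}$. Now $\mathcal L_n$ has degree zero, and its restriction to $C_\Lambda$ satisfies assertion 1.

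*A global de Rham class.* Let $\mathcal K$ be the complex $[\Omega^1_{\mathcal X/\mathcal O_k}\to\Omega^2_{\mathcal X/\mathcal O_k}]$ modulo $p$-power torsion, placed in degrees 1 and 2. Its terms are coherent and $\mathcal X$ is proper, so its hypercohomology groups are finitely generated $\mathbb Z_p$-modules. Hence
$$\mathbb H^2(\mathcal X,\mathcal K)=\varprojlim_n\mathbb H^2(\mathcal X,\mathcal K\otimes^{\mathbf L}\mathbb Z/p^n).$$
Thus the classes $d\log\gamma_n$ come from a single class $\gamma\in\mathbb H^2(\mathcal X,\mathcal K)$. On $\mathcal X_{R'}$ we obtain
$$\gamma-c_{\rm dR}(\mathcal L_n)=p^n\xi_n,\qquad\xi_n\in\mathbb H^2(\mathcal X_{R'},\mathcal K).\tag{5}$$

*Bounding $\xi_n$.* On $\mathcal X_R$, let $\mathcal Q$ be the image of $\mathcal K^1$ in the sheaf of relative differentials of the generic fibre. Put $\mathcal I=\ker(\mathcal K\to\mathcal Q[-1])$. The sheaf $\mathcal Q$ and the terms of $\mathcal I$ are coherent and torsion-free. The differential of $\mathcal I$ is $R$-linear, because sections of $\mathcal I^1$ are generically multiples of $dt$. Base change along the ind-étale map $R\to R'$ gives an exact sequence
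$$\mathbb H^2(\mathcal X_R,\mathcal I)\otimes_RR'\to\mathbb H^2(\mathcal X_{R'},\mathcal K)\to H^1(\mathcal X_R,\mathcal Q)\otimes_RR' .$$
It maps to the last three terms of (1) for $A=\Lambda$. The two $R$-modules appearing in the outer terms are finitely generated. So those terms have bounded images in $H_\Lambda\,dt$ and in $\Lambda$, respectively.

In particular $\deg\gamma=p^n\deg\xi_n$ tends to zero, so $\deg\gamma=\deg\xi_n=0$. Let $p^a$ kill the torsion of $H^1(\mathcal X_R,\mathcal Q)$. Then $p^a\xi_n$ comes from the left-hand term. So the $\xi_n$ are represented in (1) by elements $h_n\,dt$, where $(h_n)$ is a bounded sequence in $H_\Lambda$.

The class $\gamma$ is defined over $L$ and has degree zero, so it is represented by $h\,dt$ with $h\in H$. By (5),
$$\mu_P(\mathcal L_n)=\mu_P(h)-p^n\mu_P(h_n).$$
By Lemma 3.1(2), this tends to $\mu_P(h)\in L$. ∎

## 4. Proof of Theorem A for projective curves

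Let $K=k_0(B)$, where $k_0$ is finitely generated and $B$ is a projective curve over $k_0$. Embed $k_0$ in $E=\overline{\mathbb Q}_p$. Its image lies in a finite extension $k$ of $\mathbb Q_p$. Put $L=E(B)$, and fix $t$ and $\Lambda$ as in §3.

Let $C/K$ be a projective curve of genus $g\ge2$. Let $\Delta$ be either $\pi_1(C_{\overline K})$ or its maximal pro-$p$ quotient; in the first case $p$ is arbitrary. Let $\Pi$ be the corresponding extension of $G_K$ by $\Delta$, and let $s$ be a section.

Choose open subgroups $\Delta=\Delta_0\supset\Delta_1\supset\cdots$ of $\Delta$ that are normal in $\Pi$ and have trivial intersection. The groups $\Delta_m\,s(G_K)$ define geometrically connected étale covers $C_m\to C$, the *neighbourhoods* of $s$. A point of $C(K)$ induces $s$, up to conjugacy, if and only if it lifts to $\varprojlim C_m(K)$.

### 4.1. The cycle class of a section

Choose a smooth projective surface $X\to B$ with generic fibre $C$. Let $X^\circ\to B^\circ$ be its restriction to a nonempty affine open over which it is smooth. The following construction is standard [Mo, EW, St].

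**Lemma 4.1.** *There is a class $c(s)\in\varprojlim_n H^2(X^\circ,\mu_{p^n})$ with the following property. For each $n$ there is an $m$ such that, for every field $M\supset K$ and every $x\in C(M)$ lifting to $C_m(M)$,*
$$c(s)=c_1(\mathcal O(x))\quad\text{in }H^2(C_M,\mu_{p^n}).$$
*In particular $c(s)$ has degree one on $C$.*

*Proof.* Put $\pi=\pi_1(B^\circ)$. The family $X^\circ$ gives an extension $\Pi^\circ$ of $\pi$ by $\Delta$, and $\Pi=\Pi^\circ\times_\pi G_K$. We first check that the map $\sigma:G_K\to\Pi^\circ$ given by $s$ factors through $\pi$.

Let $I\subset D$ be inertia and decomposition groups at a closed point $b\in B^\circ$. Then $\sigma(I)\subset\Delta$. Suppose that $\sigma(I)\not\subset\Delta_m$ for some $m$. The group $\Delta_m\sigma(D)$ defines an étale cover of the fibre $X_b$, with geometric group $\Delta'=\Delta_m\sigma(I)$. Since $\Delta'/\Delta_m$ is cyclic and nontrivial, the $G_{k_0(b)}$-equivariant map
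$$I=\widehat{\mathbb Z}(1)\to(\Delta')^{\rm ab}$$
is nonzero. But the target is a Tate module of a Jacobian over a finitely generated field, so it has weight $-1$, whereas the source has weight $-2$. This is a contradiction. Hence $\sigma$ kills all these inertia groups and descends to a section of $\Pi^\circ\to\pi$.

The scheme $X^\circ\times_{B^\circ}X^\circ$ is an iterated fibration in aspherical curves. So its cohomology with coefficients $\mu_{p^n}$ is that of $\Pi^\circ\times_\pi\Pi^\circ$. In the pro-$p$ case we use here that a surface group and its pro-$p$ completion have the same cohomology with coefficients $\mathbb Z/p^n$. Define $c(s)$ by pulling back the class of the diagonal along
$$(\mathrm{id},\sigma\circ\mathrm{pr}):\Pi^\circ\to\Pi^\circ\times_\pi\Pi^\circ .$$

Modulo $p^n$, the class of the diagonal is inflated from the quotient by $\Delta_m\times\Delta_m$, for some $m$. If $x$ lifts to $C_m(M)$, its section is conjugate to one that agrees with $s$ modulo $\Delta_m$. So on $C_M$ the class $c(s)$ is the pullback of the diagonal along $(\mathrm{id},x)$, which is $c_1(\mathcal O(x))$. ∎

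**Proposition 4.2.**

1. *$C(\Lambda)\ne\emptyset$.*
2. *For every relation $P$ on $C_L$ there is an $a_P\in L$ with the following property. If, for each $n$, the point $x_n\in C(\Lambda)$ lifts to $C_n(\Lambda)$, then $\mu_P(x_n)\to a_P$.*

*Proof.* Put $c=(2g-2)c(s)-c_1(\omega_{X^\circ/B^\circ})$. It has degree zero, and its geometric image is $G_{k_0}$-invariant. Consider the restriction map
$$H^2(X_{\bar k_0},\mathbb Q_p(1))\to H^2(X^\circ_{\bar k_0},\mathbb Q_p(1)).$$
Its cokernel embeds in the dual of $H^1((X\setminus X^\circ)_{\bar k_0},\mathbb Q_p(1))$. That dual has weights 1 and 2, so it has no invariants. The kernel lies in $\operatorname{NS}(X_{\bar k_0})\otimes\mathbb Q_p$, a direct summand on which $G_{k_0}$ acts through a finite group. So the kernel is itself a direct summand, and the restriction map is surjective on invariants.

Thus a nonzero multiple of $c|_{X_E^\circ}$ extends to a $G_k$-invariant class in $H^2(X_E,\mathbb Z_p(1))$. Proposition 3.3 gives $N\ge1$ and bundles $\mathcal L_j\in\operatorname{Pic}^0(C_\Lambda)$ such that $c_1(\mathcal L_j)=Nc$ modulo $p^j$, and such that $\mu_P(\mathcal L_j)$ has a limit in $L$. Write this limit as $Na_P$.

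(1) The image of $c(s)$ in the Tate module $T_p\operatorname{Br}(C_\Lambda)$ is killed by $N(2g-2)$. A Tate module is torsion-free, so the image is zero. Hence $c(s)$ modulo $p$ is the class of a line bundle on $C_\Lambda$, whose degree is $1$ modulo $p$. So $C_\Lambda$ has a closed point of degree prime to $p$. This point is rational, by Lemma 3.1(1).

(2) Fix $j$. By Lemma 4.1 and the Kummer sequence, for all large $n$ the bundle
$$\big(\mathcal O((2g-2)x_n)\otimes\omega^{-1}\big)^{N}\otimes\mathcal L_j^{-1}$$
is a $p^j$-th power in $\operatorname{Pic}^0(C_\Lambda)$. By Lemma 3.1(3), $|N\mu_P(x_n)-\mu_P(\mathcal L_j)|\le c_P|p|^j$, with $c_P$ independent of $j$ and $n$. Now let $j\to\infty$. ∎

### 4.2. Passing to the limit

Now let $K$ be any finitely generated field, and let $C/K$ be non-isotrivial. The residue field of the moduli point of $C$ contains a transcendental element $t\in K$. Extend $t$ to a transcendence basis $t,t_2,\dots,t_d$ of $K$. Let $k_0$ be the algebraic closure of $\mathbb Q(t_2,\dots,t_d)$ in $K$. Then $K=k_0(B)$ as above, and $C_L$ is non-constant because $t\notin E$.

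It suffices to show that $\varprojlim C_m(K)$ has exactly one element.

Each $C_m$ carries the section $s$, with neighbourhoods $(C_n)_{n\ge m}$. So Proposition 4.2 applies to each $C_m$. It gives an element $a_P\in L$ for each relation $P$ on $(C_m)_L$. Define
$$S=\Big\{(y_m)\in\varprojlim C_m(\overline L)\ :\ \mu_P(y_m)=a_P\text{ for all }m\text{ and all relations }P\text{ on }(C_m)_L\Big\}.$$

*The set $S$ is nonempty.* Choose points $x_n\in C_n(\Lambda)$, using Proposition 4.2(1). Fix a nonprincipal ultrafilter on $\mathbb N$. Let $M$ be the ring of bounded sequences in $\Lambda$, modulo the sequences that tend to zero along the ultrafilter. This is a field containing $\Lambda$. By Lemma 3.1(2), $\delta$ acts on it termwise, so $M$ is a differential extension of $L$.

A sequence of $\Lambda$-points of a projective variety has a limit $M$-point: scale the homogeneous coordinates of each point to have maximum absolute value 1. This limit is compatible with morphisms. A function regular at the limit takes there the limit of its values.

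Let $y_m\in C_m(M)$ be the limit of the images of the $x_n$, for $n\ge m$. The points $y_m$ are compatible. By formula (3) and Proposition 4.2(2), $\mu_P(y_m)=a_P\in L$ for all $m$ and $P$. By Proposition 2.1, $y_0$ is algebraic over $L$, and hence so is every $y_m$. Embedding the algebraic closure of $L$ in $M$ into $\overline L$ gives an element of $S$.

*The set $S$ has at most one element.* Let $(y_m)$ and $(y'_m)$ lie in $S$. By Proposition 2.2, every divisor $y_m-y_m'$ is null. So is its push-forward to any cover dominated by $(C_m)_{\overline L}$. Since $\varprojlim(C_m)_{\overline L}$ is the universal profinite or pro-$p$ cover of $C_{\overline L}$, Proposition 2.3 shows that $(y_m)=(y'_m)$.

*Descent.* The set $S$ is stable under $G_L$, because all $a_P$ lie in $L$. So its unique element lies in $\varprojlim C_m(L)$. Conversely, every element of $\varprojlim C_m(L)$ lies in $S$, by Proposition 4.2(2) applied to constant sequences. Thus $\varprojlim C_m(L)$ has exactly one element.

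The group $\operatorname{Aut}(E/k_0)$ acts on $L=E(t)\otimes_{k_0(t)}K$ with fixed field $K$. The tower $(C_m)$ is defined over $K$, so this group acts on $\varprojlim C_m(L)$ and fixes its unique element. That element therefore lies in $\varprojlim C_m(K)$. This proves Theorem A for projective curves, in both the profinite and the pro-$p$ form. ∎

## 5. Affine curves and the corollaries

We use the following observation.

$(*)$ *Let $C'\to C$ be a Galois cover of projective curves over $\overline K$ with branch locus $D$, and let $C'$ have genus at least 2. If $C'$ is isotrivial, then so is $C\setminus D$.*

Indeed, all automorphisms of $C'$ are defined on its model over $\overline{\mathbb Q}$. So the quotient and the branch locus descend as well.

**Proof of Theorem A for affine curves.** Let $s$ be a section for $U=C\setminus D$. Form neighbourhoods $U_m$ as in §4, with compactifications $C_m$. For large $m$, the curve $C_m$ has genus at least 2, and the geometrically Galois cover $C_m\to C$ has branch locus exactly $D$. By $(*)$, $C_m$ is non-isotrivial.

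By §4, the section of $\pi_1(C_m)$ induced by $s$ comes from a unique point $x_m\in C_m(K)$. Uniqueness makes these points compatible. They define a point of $\varprojlim C_m$ with residue field $K$. Its decomposition group inside $s(G_K)$ surjects onto $G_K$, so it equals $s(G_K)$. Hence $s(G_K)$ lies in a decomposition group of a point of $C(K)$. The section is geometric if that point lies in $U$, and cuspidal otherwise. ∎

**Proof of Corollary B.** We must show that $s(G_K)$ fixes a nontrivial valuation of $\overline{K(C)}$ that is trivial on $K$. A nonconstant map $C\to\mathbb P^1$ makes $G_{K(C)}$ a subgroup of $G_{K(\mathbb P^1)}$, so we may assume that $C=\mathbb P^1$.

Choose a decreasing cofinal sequence of open subgroups $\Delta_m\subset G_{\overline K(C)}$ that are normal in $G_{K(C)}$. The groups $\Delta_ms(G_K)$ define ramified covers $C_m\to\mathbb P^1$. Let $\tau\in K$ be transcendental. For large $m$, the curve $C_m$ has genus at least 2 and the branch locus contains $0,1,\infty,\tau$. These four points have transcendental cross-ratio, so $C_m$ is non-isotrivial by $(*)$. Conclude as in the affine case. ∎

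**Lemma 5.1.** *Let $U$ be a hyperbolic curve over a finitely generated field $K$, and let $K'/K$ be finite Galois. A section that becomes geometric over $K'$ is geometric.*

*Proof.* The set $\varprojlim U_m(K')$ is nonempty. It has at most one element, by injectivity for each $U_m$. So its element is fixed by $\operatorname{Gal}(K'/K)$. ∎

**Proof of Corollary C.** Theorem A covers non-isotrivial curves. An isotrivial curve becomes, over a finite Galois extension, the base change of a curve over a number field. Saïdi [Sa] proved that the conjecture over number fields implies the conjecture for such base changes. Now apply Lemma 5.1. ∎

## 6. Proof of Theorem D

We use two known results.

- A family of hyperbolic curves over a variety in characteristic zero gives a short exact sequence of fundamental groups. In the geometric fundamental group of a hyperbolic polycurve, open subgroups have trivial centralizer [H2, Proposition 2.4].
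- Over a finitely generated field, every open homomorphism over the Galois group from the fundamental group of a variety to that of a hyperbolic curve comes from a dominant morphism [Mo, Theorem A].

We argue by induction on $\dim Y$, the case of a point being trivial. Let $Y\to Z$ be the last family in the tower, with geometric fibre group $\Delta$. Let $\varphi:\pi_1(X)\to\pi_1(Y)$ be open. By induction, after conjugating $\varphi$, its composite with $\pi_1(Y)\to\pi_1(Z)$ is induced by a morphism $X\to Z$.

Put $T=Y\times_ZX$. Then $\pi_1(T)=\pi_1(Y)\times_{\pi_1(Z)}\pi_1(X)$, so $\varphi$ defines a section $s$ of $\pi_1(T)\to\pi_1(X)$. Let $K=k(X)$ and $U=T_K$. Pulling back along the surjection $G_K\to\pi_1(X)$ gives a section $s_K$ for the curve $U$.

Put $\Gamma=\varphi^{-1}(\Delta)$. Then $\varphi(\Gamma)$ is open in $\Delta$. For $\gamma\in\Gamma$, the element $s(\gamma)$ acts on $\Delta$ as conjugation by $\varphi(\gamma)$.

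*The section $s_K$ is geometric.* Suppose first that $U$ is non-isotrivial. If $s_K$ were cuspidal, the open subgroup $\varphi(\Gamma)$ would normalize a cuspidal inertia group. This is impossible, since such a group is its own normalizer in $\Delta$ and has infinite index. So $s_K$ is geometric by Theorem A.

Suppose instead that $U$ is isotrivial. For some finite Galois extension $K'/K$ we have $U_{K'}\cong U_0\times_{k'}K'$, where $k'$ is the algebraic closure of $k$ in $K'$. Spread this isomorphism out over a $k'$-variety $X'\to X$ with function field $K'$. Then $s$ gives a homomorphism $\psi:\pi_1(X')\to\pi_1(U_0)$ over $G_{k'}$.

On the preimage of $\Gamma$ in $\pi_1(X')$, the maps $\psi$ and $\varphi$ take values in $\Delta$ and induce the same inner automorphisms. They agree there, since $\Delta$ has trivial centre. Hence $\psi$ is open. By Mochizuki's theorem $s_K$ becomes geometric over $K'$, and by Lemma 5.1 it is geometric.

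*Extension over $X$.* Let $x\in U(K)$ induce $s_K$. Choose a characteristic open subgroup $\Delta_1\subset\Delta$ whose cover has compactification of genus at least 2. The group $\Delta_1s(\pi_1(X))$ defines a cover $T_1\to T$, to which $x$ lifts. This cover is again a family of hyperbolic curves over $X$ [H2, Proposition 2.3].

Its compactification $\overline{T_1}\to X$ is proper and has no rational curves in its fibres. Since $X$ is smooth, every rational section of it extends. So $x$ extends to a section $X\to\overline T$.

If this section met $\overline T\setminus T$, it would do so along a prime divisor of $X$. The inertia group of that divisor in $G_K$ would then map onto a nontrivial subgroup of a cuspidal inertia group in $\Delta\subset\pi_1(T)$. This is impossible, because $G_K\to\pi_1(T)$ factors through $\pi_1(X)$. We obtain a morphism $X\to T\to Y$. It induces $\varphi$, because $G_K\to\pi_1(X)$ is surjective.

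*Uniqueness.* By induction, two morphisms inducing $\varphi$ have the same projection to $Z$. They thus give two points of $U(K)$. Consider an element of $\pi_1(Y_{\bar k})$ conjugating one induced homomorphism to the other. Its image in $\pi_1(Z_{\bar k})$ centralizes an open subgroup, so the element lies in $\Delta$. The two points therefore have conjugate sections, and they are equal by injectivity. ∎
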